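\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate,geometry}
\usepackage[T1]{fontenc}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbT}{\mathbb T}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbC}{\mathbb C}
\newcommand{\bbE}{\mathbb E}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\var}{var}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title{Smooth Steady Universal Mixers in Dimensions Three and Higher}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In every dimension $d\ge3$, we construct smooth time-independent incompressible flows that mix exponentially, both on the cube with no-flow boundary conditions and on the torus. Such flows also exist on every closed orientable three-manifold and on every nontrivial product of compact connected manifolds of total dimension at least three. On the square and the two-torus we obtain time-periodic exponential mixers that are Lipschitz and bounded in $W^{s,p}$ for all $s<1+\frac2p$.
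\end{abstract}

\section{Introduction}

A scalar $\rho$ that is stirred by an incompressible fluid and does not diffuse solves
\begin{equation}\label{1.1}
\rho_t+u\cdot\nabla\rho=0,\qquad \nabla\cdot u=0.
\end{equation}
Our domain $Q_d$ is either the cube $(0,1)^d$, with the no-flow condition $u\cdot n=0$ on its faces, or the torus $\bbT^d=\bbR^d/\bbZ^d$. The initial datum $\rho_0$ always has mean zero. We ask how regular, and how simple in time, a single velocity field can be if it is to mix all initial data as fast as possible. We use the terminology of Elgindi and Zlato\v s \cite{EZ}.

\begin{definition}\label{D.1}
Let $f\in L^\infty(Q_d)$ have mean zero, and extend it by zero outside the cube.
\begin{enumerate}[(i)]
\item The \emph{functional mixing scale} of $f$ is $\|f\|_{\dot H^{-1/2}}^2\|f\|_\infty^{-2}$. Given $\kappa\in(0,1)$, its \emph{geometric mixing scale} is the infimum of those $\eps$ for which all averages of $f$ over balls of radius $\eps$ have modulus at most $\kappa\|f\|_\infty$.
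\item A field $u$ is a \emph{universal mixer} if these scales of $\rho(\cdot,t)$ tend to $0$ for all $\kappa$ and all bounded $\rho_0$. It is an \emph{almost-universal exponential mixer} if, in addition, for each $\sigma>0$ they decay exponentially whenever $\rho_0\in L^\infty\cap H^\sigma$, at a rate depending only on $\sigma$.
\end{enumerate}
\end{definition}

Decay faster than exponential is impossible when $u$ is bounded in $W^{1,p}$ with $p>1$ \cite{CL}. Exponential decay was achieved in \cite{ACM,YZ} by fields that depend on $\rho_0$. The main theorem of \cite{EZ} gives, for each $d\ge2$, a time-periodic almost-universal exponential mixer on $Q_d$. It is bounded in $W^{s,p}$ for $s<\frac{\sqrt5-1}2+\frac1p$ but is not Lipschitz. That paper asks whether smooth examples exist on $\bbT^d$ for $d\ge3$, and whether time-independent universal mixers exist on $Q_d$.

Much has since been done on the torus. Spatially regular exponential mixers with random time dependence were found in \cite{BBP,BCG}, and in all dimensions in \cite{Me}. Lipschitz time-periodic ones on $\bbT^2$ were found in \cite{MSW,ELM}. These consist of piecewise linear shears, whose Sobolev regularity ends at $s=1+\frac1p$. Most recently, Jiang and Zhang \cite{JZ} constructed a smooth time-independent exponential mixer on $\bbT^3$, and hence on $\bbT^{3k}$. They left the other dimensions open. For the cube we know of no improvement on \cite{EZ} among time-periodic fields.

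The following theorem answers both questions of \cite{EZ} for all $d\ge3$ and both boundary conditions. It also improves the known regularity for $d=2$.

\begin{theorem}\label{T.1}
Let $d\ge2$ and let $Q_d$ be the cube or the torus. There is a divergence-free field $u$, satisfying no-flow or periodic boundary conditions, such that for every $\sigma>0$ there are $C_\sigma,\gamma_\sigma>0$ with
\begin{equation}\label{1.2}
\Big|\int_{Q_d}\rho(x,t)g(x)\,dx\Big|\le C_\sigma e^{-\gamma_\sigma t}\|\rho_0\|_{H^\sigma}\|g\|_{H^\sigma}
\end{equation}
for all $t\ge0$, all $g$, and all mean-zero solutions of \eqref{1.1}. In particular, $u$ is a universal mixer and an almost-universal exponential mixer. It has the following regularity.
\begin{enumerate}[(i)]
\item If $d\ge3$, then $u$ is independent of time and belongs to $C^\infty(\overline{Q_d})$.
\item If $d=2$, then $u$ is time-periodic and smooth away from at most eight points of $\overline{Q_2}$. It is bounded uniformly in time in $W^{1,\infty}(Q_2)$, and in $W^{s,p}(Q_2)$ for all $p\in[1,\infty)$ and $s<1+\frac2p$.
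\end{enumerate}
\end{theorem}

Part (i) is a case of a more general statement. Below, manifolds may have boundary and corners, a \emph{volume} is a smooth positive density, and a vector field is \emph{no-flow} if it is tangent to all boundary faces. A flow $\varphi^t$ preserving a volume of total mass one is \emph{exponentially mixing} if there are $\ell,C,\gamma>0$ such that
\begin{equation}\label{1.3}
\Big|\int (f\circ\varphi^t)\,g-\int f\int g\Big|\le Ce^{-\gamma t}\|f\|_{C^\ell}\|g\|_{C^\ell}\qquad\text{for all smooth $f,g$ and $t\ge0$.}
\end{equation}

\begin{theorem}\label{T.2}
Let $M$ be either
\begin{enumerate}[(i)]
\item a product $M_1\times M_2$ of compact connected manifolds with $\dim M_1\ge2$ and $\dim M_2\ge1$, or
\item a closed connected orientable three-manifold.
\end{enumerate}
Then every volume of mass one on $M$ is preserved by a smooth time-independent no-flow vector field whose flow is exponentially mixing.
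\end{theorem}

{\it Remarks.} 1. Some regularity of $\rho_0$ is necessary, because no flow has a mixing rate valid for all bounded data \cite[Theorem 1(ii)]{EZ}. Time dependence is necessary on the square, where a steady flow conserves its stream function.
\smallskip

2. The strongest conceivable form of Theorem \ref{T.1} would also have $u$ smooth when $d=2$. We have not been able to prove or disprove this. The range in (ii) stops at the line $s=1+\frac2p$, beyond which $W^{s,p}\subseteq C^1$.
\smallskip

3. Theorem \ref{T.2}(i) includes cylindrical containers with any smooth cross-section, solid tori, and spherical shells.
\smallskip

4. Dolgopyat and Pesin asked whether every closed manifold carries an exponentially mixing volume-preserving system (see \cite{O}, which has examples of low regularity in dimensions $d\ge4$). The time-one maps from Theorem \ref{T.2} give a smooth answer for the closed manifolds listed there. We do not settle the general case.

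\bigskip
{\bf Related results in dynamical systems, and the method.}
Our flows agree, off a null set, with a torus extension of a suspension of the cat map. The first step in Section \ref{S3} is the surgery of Jiang and Zhang \cite{JZ}, a degenerate form of Fried's \cite{F}, which replaces a periodic orbit by a circle containing equilibria. Passing mixing through the resulting singular conjugacy by a cutoff is also done in \cite{JZ}. That paper proposes torus extensions as the way to higher dimensions, and names their mixing as the main difficulty. Earlier, MacKay \cite{Ma} used the relation between the cat map and the figure-eight knot to build a steady mixing flow in a knotted container.

Two further ingredients are needed. The first is exponential mixing of the torus extension. Without the torus factor this is a theorem of Tsujii and Zhang \cite{TZ}, and for related results on extensions of maps see \cite{D2,Le}. We need a bound of the type introduced by Dolgopyat \cite{D1}, and we get it from a second moment estimate after choosing the roof function and the cocycle at random. Random cocycles were used by Gossart \cite{G} to study traces. The second ingredient is a way to fit the model into a prescribed manifold (Lemmas \ref{L.3.2} and \ref{L.3.3}). Filling a manifold with a model up to a null set goes back to Katok \cite{K}. He slows the dynamics down near that set, which destroys exponential mixing. We instead fill the manifold along a vector field of constant negative divergence. For $d=2$ we use the quotient of the cat map by $\pm1$, as in \cite{K} and in pseudo-Anosov stirring \cite{BAS}.

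\section{Mixing for a Model Flow}\label{S2}

\subsection{The model and its coding}

Let $A=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$. Its eigenvalues are $\Lambda^{\pm1}$, where $\Lambda=e^\lambda=\frac{3+\sqrt5}2$. Let $\Sigma_0:=\bbT^2\setminus\{0\}$ and
\[
E_0:=(\Sigma_0\times\bbR)/\{(p,s+1)\sim(Ap,s)\},
\]
with the vector field $\partial_s$ and the volume $dp\,ds$. Throughout this section we fix an integer $m\ge0$ and a connected finite cover $E$ of $E_0$. (Theorem \ref{T.1} only needs $E=E_0$.) The preimage $\Sigma$ of $\{s=0\}$ is a finite cover of $\Sigma_0$, and $E$ is the mapping torus of a lift $F:\Sigma\to\Sigma$ of $A$ which permutes the components of $\Sigma$ transitively.

Let $\mu$ be normalized area on $\Sigma$. We take derivatives on $\Sigma$ in flat coordinates, regard functions on $\bbT^2$ as functions on $\Sigma$, and write $S_nh:=\sum_{j=0}^{n-1}h\circ F^j$. Let $|p|$ be the distance from the projection of $p$ to $0\in\bbT^2$. Using eigencoordinates at $0$, we see that
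\begin{equation}\label{2.1}
\text{if $|F^ip|<\tfrac1{10}$ for all $|i|\le L$, then $|p|\le\Lambda^{-L}$.}
\end{equation}

Call a smooth map $(\tau,\psi):\bbT^2\to[\frac34,\frac54]\times\bbR^m$ \emph{admissible} if it equals $(1,0)$ near $0$. The \emph{model flow} is translation in $s$ on
\[
W:=(\Sigma\times\bbT^m\times\bbR)/G,\qquad G(p,y,s):=(Fp,\ y+\psi(p),\ s-\tau(p)).
\]
It preserves the measure $d\mu\,dy\,ds$, whose total mass we denote by $|W|$.

Take a Markov partition for $A$ into small open rectangles that do not contain $0$ \cite{AW}. Their lifts form a Markov partition for $F$, with $Q$ elements, say. This identifies $(\Sigma,F,\mu)$ with the shift on a stationary finite Markov chain. The chain is irreducible. Indeed, the closure of the union of the rectangles in a communicating class is $F$-invariant, and its boundary is a finite union of stable and unstable segments. The total lengths of these two kinds of segments are preserved by $F$, and are also multiplied by $\Lambda^{\mp1}$, so they vanish. The set is thus an invariant union of components, hence all of $\Sigma$. In particular, $F$ is ergodic.

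For a function $h$ on the shift space, let $\var_jh$ be its largest oscillation on a cylinder that fixes the coordinates in $[-j,j]$. With $\beta:=\Lambda^{-1/2}$, let $\cB$ be the space with norm
\[
\|h\|:=|h|_\infty+\sup_{j\ge0}\beta^{-j}\var_jh,
\]
and let $\cB^+$ be the subspace of functions of the coordinates in $[0,\infty)$. Functions on $\Sigma$ satisfy $\var_jh\le C\beta^{2j}\|h\|_{C^1}$. Finally, for $\nu=(z,k)\in\bbC\times\bbZ^m$ let $|\nu|:=|z|+|k|$ and
\[
\phi_\nu:=-z\tau+2\pi ik\cdot\psi,\qquad I_n^\nu(f,g):=\int_\Sigma e^{S_n\phi_\nu}\,(f\circ F^n)\,g\,d\mu.
\]

\subsection{A random choice of $(\tau,\psi)$}

We first show that one orbit rarely stays close to the points of another. Given $n$, let $L:=\lfloor\sqrt n\rfloor$. For $p,q\in\bbT^2$, say that $p$ \emph{follows} $q$ if for each $0\le i<n$, either $|A^ip|<\frac1{10}$ or $A^ip$ is within $\Lambda^{-2L}$ of $\{q,Aq,\dots,A^{n-1}q\}$.

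\begin{lemma}\label{L.2.1}
For all large $n$ and all $q$, the set of $p$ that follow $q$ has area at most $e^{-n/2}$.
\end{lemma}

\begin{proof}
Let $U$ be the closed $\Lambda^{-L}$-neighborhood of $\{0\}\cup\{A^jq:|j|\le2n\}$. Suppose that $p$ follows $q$ and $L\le j<n-L$. If $|A^ip|<\frac1{10}$ for all $|i-j|\le L$, then $A^jp\in U$ by \eqref{2.1}. Otherwise one such $A^ip$ is within $\Lambda^{-2L}$ of some $A^{i'}q$ with $0\le i'<n$, and applying $A^{j-i}$ again gives $A^jp\in U$. Hence $p':=A^Lp$ satisfies $A^{jL}p'\in U$ for $0\le j<N:=\lfloor\frac{n-1}L\rfloor-1$.

The intersection of $U$ with an unstable segment of length at most $2$ is covered by $Cn$ segments of length at most $2\Lambda^{-L}$. Each of these is mapped by $A^L$ to a segment of length at most $2$. By induction, the points $p'$ on a unit unstable segment are covered by $(Cn)^N$ segments of length at most $2\Lambda^{-NL}$. Their total length is at most $e^{-\lambda n+O(\sqrt n\log n)}$. Since $\lambda>\frac12$, averaging over translates of the segment finishes the proof.
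\end{proof}

In the next lemma it is essential that $c$ does not depend on $K$.

\begin{lemma}\label{L.2.2}
There are an admissible $(\tau,\psi)$ and $c\in(0,1)$ with the following property. For each $K\in\mathbb N$ and all large enough $n$,
\[
|I_n^\nu(f,g)|\le e^{-cn}\|f\|\,\|g\|
\]
whenever $f,g\in\cB$, $|\re z|\le c$, and $e^{n/K}\le|\nu|\le e^{cn}$.
\end{lemma}

\begin{proof}
Let $\chi:[0,\infty)\to[0,1]$ be smooth, equal to $1$ on $[0,\frac14]$ and to $0$ on $[\frac12,\infty)$. Let $P_j$ be a maximal $\frac14\Lambda^{-2j}$-separated subset of $\{p\in\bbT^2:|p|\ge\frac1{10}\}$, and for $a\in P_j$ let $\chi_{j,a}(p):=\chi(\Lambda^{2j}|p-a|)$. Let $\omega_{j,a}\in\bbR^{1+m}$ be independent random vectors with a common smooth density supported in the unit ball, and put
\[
(\tau,\psi):=(1,0)+\sum_{j\ge j_0}e^{-j^{3/2}}\sum_{a\in P_j}\omega_{j,a}\,\chi_{j,a}.
\]
The bumps of each generation have bounded overlap, so the series converges in every $C^\ell$. If $j_0$ is large, every realization is admissible.

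Fix $K$, let $n$ be large, and assume $|\re z|\le1$ and $|\nu|\ge\frac12e^{n/K}$. If $p$ does not follow $q$, there is $a\in P_L$ with $1\le S_n\chi_{L,a}(p)\le n$ and $S_n\chi_{L,a}(q)=0$. Then $S_n\phi_\nu(q)$ does not involve $\omega:=\omega_{L,a}$, while $S_n\phi_\nu(p)$ involves it only through the term $\xi\cdot\omega$, where
\[
\xi:=e^{-L^{3/2}}S_n\chi_{L,a}(p)\,(-z,2\pi ik).
\]
We have $|\re\xi|\le1$ and $|\im\xi|\ge e^{n/(2K)}$ for large $n$. Integrating by parts $4K$ times gives $|\bbE e^{\xi\cdot\omega}|\le e^{-n}$. Since $0<\tau<2$ for all values of the remaining variables, it follows that
\[
\Big|\bbE\Big[e^{S_n\phi_\nu(p)}\,\overline{e^{S_n\phi_\nu(q)}}\Big]\Big|\le e^{4|\re z|n}e^{-n}.
\]
For the other pairs we use the trivial bound $e^{4|\re z|n}$ and Lemma \ref{L.2.1}. Expanding the square, we obtain for any measurable $B,B'\subseteq\Sigma$
\begin{equation}\label{2.2}
\bbE\,|I_n^\nu(1_B,1_{B'})|^2\le2e^{4|\re z|n-n/2}.
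\end{equation}

Let $\eps:=\frac1{16}(4\log Q+m+9)^{-1}$ and $l:=\lfloor\eps n\rfloor$. Define
\[
Z_n:=\sum_{B,B'}\sum_k\int|I_n^\nu(1_B,1_{B'})|^2\,d\re z\,d\im z,
\]
where $B,B'$ run over the cylinders on $[-l,l]$, and $\nu$ is restricted by $|\re z|\le2\eps$ and $\frac12e^{n/K}\le|\nu|\le2e^{\eps n}$. By \eqref{2.2},
\[
\bbE Z_n\le CQ^{4l}e^{(m+9)\eps n-n/2}\le Ce^{-7n/16}.
\]
By the Borel--Cantelli lemma there is a realization such that for each $K$ we have $Z_n\le e^{-n/4}$ for all large $n$. We fix it.

Since $I_n^\nu$ is holomorphic in $z$, the mean value inequality on discs of radius $\eps$ gives $|I_n^\nu(1_B,1_{B'})|\le Ce^{-n/8}$ when $|\re z|\le\eps$ and $e^{n/K}\le|\nu|\le e^{\eps n}$. Approximating $f,g$ by functions constant on the cylinders, we get for these $\nu$
\[
|I_n^\nu(f,g)|\le C\big(Q^{4l}e^{-n/8}+\beta^le^{2|\re z|n}\big)\|f\|\,\|g\|.
\]
As $Q^{4l}\le e^{n/16}$, the claim holds with $c:=\frac\eps4\log\frac1\beta$.
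\end{proof}

\subsection{Exponential mixing of the model}

From now on $(\tau,\psi)$ is as in Lemma \ref{L.2.2}. Sinai's lemma \cite[Proposition 1.2]{PP} says that a real function with $\var_j=O(\beta^{2j})$ has the form $h^++\eta-\eta\circ F$, with real $h^+\in\cB^+$ and $\eta\in\cB$. Applying it to the components of $(\tau,\psi)$ gives
\[
\phi_\nu=\phi_\nu^++\eta_\nu-\eta_\nu\circ F,
\]
with all terms linear in $\nu$. For $|\re z|\le1$ we have $\|e^{\pm\eta_\nu}\|\le C(1+|\nu|)$ and $|e^{S_n\phi_\nu^+}|\le Ce^{2|\re z|n}$.

Let $\cL$ be the transfer operator of the one-sided chain, so that $\int f\,\cL g\,d\mu=\int(f\circ F)\,g\,d\mu$ for one-sided $f,g$. It averages $g$ over preimages, with weights that depend on two symbols. Let $\cL_\nu g:=\cL(e^{\phi_\nu^+}g)$. For $f,g\in\cB^+$ and $|\re z|\le1$ we then have
\begin{align}
\int f\,\cL_\nu^ng\,d\mu&=I_n^\nu(e^{\eta_\nu}f,\,e^{-\eta_\nu}g),\label{2.3}\\
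\|\cL_\nu^ng\|&\le Ce^{2|\re z|n}\big((1+|\nu|)\,|g|_\infty+\beta^n\|g\|\big).\label{2.4}
\end{align}
To see \eqref{2.4}, pair off the $n$-th preimages of two sequences that agree on $[0,j]$. Within a pair the weights coincide, the values of $g$ differ by at most $\beta^{n+j}\|g\|$, and those of $S_n\phi^+_\nu$ by at most $C|\nu|\beta^j$.

\begin{lemma}\label{L.2.3}
There are $\gamma,\nu_0,C>0$, with $\beta e^{2\gamma}<1$, such that the following hold on $\cB^+$ for $|\re z|\le\gamma$.
\begin{enumerate}[(i)]
\item If $|\nu|\ge\nu_0$, then $\sum_{n\ge0}\|\cL_\nu^n\|\le|\nu|^C$.
\item For each $k$, the operator $(1-\cL_\nu)^{-1}$ is meromorphic in $z$. Over all $k$ there are finitely many poles, and they are purely imaginary.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $K>1/c$, $\gamma\le c$, and $n:=\lfloor K\log|\nu|\rfloor$. Lemma \ref{L.2.2} then applies for all large $|\nu|$. Take $\|g\|\le1$ and let $h:=\cL_\nu^ng$. By \eqref{2.4}, $\|h\|\le CD$ with $D:=|\nu|e^{2\gamma n}$. Using \eqref{2.3} with $f=\bar h$ gives
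\[
\|h\|_{L^2}^2\le CD^3e^{-cn}.
\]
Every nonempty cylinder on $[0,j]$ has measure at least $e^{-C_1(j+1)}$ for some $C_1>0$, so
\[
|h|_\infty\le e^{C_1(j+1)/2}\|h\|_{L^2}+\beta^j\|h\|.
\]
Choose $j:=\lfloor cn/(2C_1)\rfloor$ and apply \eqref{2.4} once more. This yields
\[
\|\cL_\nu^{2n}\|\le CD^{5/2}e^{-c'n}\le C\exp\Big(\frac{5n}{2K}+5\gamma n-c'n\Big),
\]
where $c'>0$ depends on neither $K$ nor $\gamma$. Fix $K$ large and $\gamma$ small. Then $\|\cL_\nu^{2n}\|\le\frac12$ for all large $|\nu|$, and (i) follows by using \eqref{2.4} for the powers below $2n$.

(ii) The unit ball of $\cB^+$ is compact in the supremum norm. By Hennion's theorem \cite{H}, this and \eqref{2.4} bound the essential spectral radius of $\cL_\nu$ by $\beta e^{2\gamma}<1$. So $z\mapsto1-\cL_\nu$ is a holomorphic family of Fredholm operators, invertible when $|\nu|\ge\nu_0$. The analytic Fredholm theorem gives (ii) after we decrease $\gamma$.
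\end{proof}

For $f\in C_c^\infty(\Sigma\times\bbT^m\times(-2,2))$, let $f^\sharp:=\sum_{n\in\bbZ}f\circ G^n$, which is a function on $W$.

\begin{lemma}\label{L.2.4}
There are $\ell,C$ such that for all such $f,g$ and all $t\ge0$, the model flow $\varphi^t$ satisfies
\[
\Big|\int_W(f^\sharp\circ\varphi^t)\,g^\sharp-\frac1{|W|}\int_Wf^\sharp\int_Wg^\sharp\Big|\le Ce^{-\gamma t}\|f\|_{C^\ell}\|g\|_{C^\ell}.
\]
\end{lemma}

\begin{proof}
{\bf Step 1.} First let $f,g\in\cB$, and let $\Pi_j$ be conditional expectation given the coordinates in $[-j,\infty)$. The Markov property shows that $\Pi_0:\cB\to\cB^+$ is bounded, and we set $g^+:=\Pi_0(e^{\eta_\nu}g)$. Telescoping the functions $\Pi_j(e^{-\eta_\nu}f)$, we write
\[
e^{-\eta_\nu}f=\sum_{j\ge0}f_j\circ F^{-j},
\]
with one-sided $f_j$ such that $|f_j|_\infty\le C(1+|\nu|)\beta^j\|f\|$. Then
\begin{equation}\label{2.5}
I_n^\nu(f,g)=\sum_{j\le n}\int e^{S_j\phi_\nu^+}f_j\,\cL_\nu^{n-j}g^+\,d\mu+\sum_{j>n}\int e^{S_n\phi_\nu^+}(f_j\circ F^{n-j})\,e^{\eta_\nu}g\,d\mu.
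\end{equation}
We sum this over $n\ge0$ when $0<\re z\le\gamma$. The first terms add up to
\[
\sum_{j\ge0}\int e^{S_j\phi_\nu^+}f_j\,(1-\cL_\nu)^{-1}g^+\,d\mu.
\]
Since $\beta e^{2\gamma}<1$, this series and the double series of the second terms converge for $|\re z|\le\gamma$, away from the poles in Lemma \ref{L.2.3}. So $\sum_nI_n^\nu(f,g)$ extends meromorphically to that strip. Outside a fixed neighborhood of the poles it is bounded by $C(1+|\nu|)^C\|f\|\|g\|$.

{\bf Step 2.} We show that the model flow is weakly mixing. An $L^2$ eigenfunction with frequency $b$ lifts to a $G$-invariant function $e^{ibs}\sum_kh_k(p)e^{2\pi ik\cdot y}$. So $e^{\phi_\nu}h_k\circ F=h_k$ with $\nu=(ib,k)$. By ergodicity $|h_k|$ is constant, and $h_k$ is constant if $\nu=0$. Suppose that $\nu\ne0$ and $h_k\neq0$, say $|h_k|=1$. Then
\[
I_n^{N\nu}(h_k^N,\bar h_k^N)=1\qquad\text{for all $n,N\in\mathbb N$.}
\]
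But if $N|\nu|\ge\nu_0$, then \eqref{2.5} and Lemma \ref{L.2.3}(i) give $I_n^{N\nu}(f,g)\to0$ as $n\to\infty$ for all $f,g\in\cB$. By density this holds for all $f,g\in L^2$, a contradiction. So all eigenfunctions are constant.

{\bf Step 3.} Now let $f,g$ be as in the lemma, and set
\[
\cC(t):=\sum_{n\ge0}\int f\big(G^n(p,y,s+t)\big)\,g(p,y,s)\,d\mu\,dy\,ds.
\]
This function is bounded and continuous. It vanishes for $t\le-4$ and equals $\int_W(f^\sharp\circ\varphi^t)g^\sharp$ for $t\ge4$. With $f_\nu(p):=\iint e^{-zs-2\pi ik\cdot y}f\,dy\,ds$, and similarly for $g$, we have for $\re z>0$
\[
\int_\bbR e^{-zt}\cC(t)\,dt=\sum_{k\in\bbZ^m}\sum_{n\ge0}I_n^\nu(f_\nu,g_{-\nu}).
\]
Integration by parts gives $\|f_\nu\|\le C_\ell(1+|\nu|)^{1-\ell}\|f\|_{C^\ell}$ for $|\re z|\le\gamma$. If $\ell$ is large, Step 1 therefore lets us move the line of Laplace inversion from $\re z=\gamma$ to $\re z=-\gamma$. We obtain
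\[
\Big|\cC(t)-\sum_jq_j(t)e^{ib_jt}\Big|\le Ce^{-\gamma t}\|f\|_{C^\ell}\|g\|_{C^\ell},
\]
with finitely many real $b_j$ and polynomials $q_j$. Let $\cC_\infty:=|W|^{-1}\int f^\sharp\int g^\sharp$. By Step 2, $\frac1T\int_0^T|\cC-\cC_\infty|^2dt\to0$. This forces $\sum_jq_j(t)e^{ib_jt}\equiv\cC_\infty$, which proves the claim for $t\ge4$. For $t<4$ it is trivial.
\end{proof}

\subsection{From the model to compact manifolds}

We will use Moser's theorem in the following form \cite{BMPR}. On a compact connected manifold with corners, any two volumes of equal mass are related by a diffeomorphism.

\begin{definition}\label{D.2}
A compact connected manifold $M$ \emph{completes} $E\times\bbT^m$ if there is a diffeomorphism $\Psi$ from $E\times\bbT^m$ onto an open full-measure subset of the interior of $M$ with two properties: $\Psi_*(dp\,ds\,dy)$ extends to a volume on $M$, and $\Psi_*\partial_s$ extends to a smooth no-flow vector field on $M$.
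\end{definition}

\begin{lemma}\label{L.2.6}
If $M$ completes $E\times\bbT^m$, then the conclusion of Theorem \ref{T.2} holds for $M$.
\end{lemma}

\begin{proof}
Take $b\in C_c^\infty((0,1))$ with $0\le b\le2$ and $\int b=1$. For $s\in[0,1]$ let
\[
a:=1+b(s)(\tau(p)-1)\ge\tfrac12,\qquad u:=a^{-1}\big(\partial_s+b(s)\psi(p)\cdot\partial_y\big).
\]
The field $u$ on $E\times\bbT^m$ preserves $a\,dp\,ds\,dy$. Outside a compact set we have $a=1$ and $u=\partial_s$, so both the field and the volume extend to $M$. Let $\varphi^t$ be the resulting flow on $M$. By Moser's theorem it suffices to prove \eqref{1.3} for it, with this volume normalized.

The return map to $\{s=0\}$ is $(p,y)\mapsto(Fp,y+\psi(p))$, and the return time is $\tau(p)$. Hence $(p,y,s)\mapsto\varphi^s(\Psi(p,0,y))$ identifies the model flow and its normalized measure with $\varphi^t$ on a full-measure subset of $M$. For $f\in C^\infty(M)$, let $\tilde f$ be its $G$-invariant pullback under this map.

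By \eqref{2.1}, for each $p$ there is $n$ with $|n|\le1+\lambda^{-1}\log\frac1{|p|}$ and $|F^np|\ge\frac1{10}$. The derivatives of $\Psi(\cdot,0,\cdot)$ are bounded on the compact set where $|p|\ge\frac1{10}$. Those of $G^n$ and $\varphi^s$ up to order $\ell$ are at most $Ce^{C|n|}$ and $Ce^{C|s|}$. From $\tilde f=\tilde f\circ G^n$ we conclude that
\[
|D^j\tilde f(p,y,s)|\le C|p|^{-C}\|f\|_{C^\ell}\qquad\text{for $j\le\ell$ and $|s|\le2$.}
\]

Let $b_0=b_0(s)\ge0$ be smooth, supported in $(-2,2)$, and positive on $[-1,1]$. Then $b_1:=b_0/\sum_nb_0\circ G^n$ has bounded derivatives and $\sum_nb_1\circ G^n=1$. With $\chi$ from Lemma \ref{L.2.2} and small $\eps>0$, let $f_\eps:=(1-\chi(|p|/\eps))\,b_1\tilde f$. Then
\[
\|f_\eps\|_{C^\ell}\le C\eps^{-C}\|f\|_{C^\ell},\qquad|f_\eps^\sharp|\le\|f\|_\infty,\qquad\|f_\eps^\sharp-\tilde f\|_{L^1(W)}\le C\eps^2\|f\|_\infty.
\]
By Lemma \ref{L.2.4}, the left side of \eqref{1.3} is at most $C(\eps^2+\eps^{-2C}e^{-\gamma t})\|f\|_{C^\ell}\|g\|_{C^\ell}$. Now take $\eps=e^{-\delta t}$ with a small $\delta>0$.
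\end{proof}

\section{Construction of the Velocity Fields}\label{S3}

For $d\ge3$ it remains to find completions. We start with the three-sphere, pass from it to a solid cylinder, and pass from the cylinder to all products. We then treat $d=2$.

\subsection{Closed three-manifolds}

Write $A=e^B$ with $B$ symmetric. Near the missing orbit $\{p=0\}$ of $E_0$, let $\theta:=s\bmod1$, and let $(v_1,v_2)$ be the coordinates of $e^{sB}p$ in an orthonormal eigenbasis of $B$. These are well defined on the quotient, and the flow of $\partial_s$ is $\dot v_1=\lambda v_1$, $\dot v_2=-\lambda v_2$, $\dot\theta=1$. With $(v_1,v_2)=\sqrt{2I}(\cos\alpha,\sin\alpha)$, the volume is $dI\,d\alpha\,d\theta$ and
\begin{equation}\label{3.1}
\dot I=2\lambda I\cos2\alpha,\qquad\dot\alpha=-\lambda\sin2\alpha.
\end{equation}
As in \cite{JZ}, we now use $\theta$ in place of $\alpha$ as the polar angle, and set $w:=\sqrt{I/\pi}\,e^{2\pi i\theta}\in\bbC$. The volume becomes Lebesgue measure in $(w,\alpha)$, and
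\[
\dot w=(\lambda\cos2\alpha+2\pi i)\,w.
\]
Both are smooth at $w=0$. Adding the circle $\{w=0\}$ to $E_0$ thus gives a closed manifold $Y_0$ that completes $E_0$.

\begin{lemma}\label{L.3.1}
$Y_0$ is diffeomorphic to $S^3$. Every closed connected orientable three-manifold completes some connected finite cover of $E_0$.
\end{lemma}

\begin{proof}
The level sets of $s$ are the pages of an open book on $Y_0$ with binding $\{w=0\}$. The page is a torus with one hole. The monodromy is $A$, untwisted near the hole along the path $e^{sB}$, $s\in[0,1]$. This path is homotopic in $SL_2(\bbR)$, with fixed endpoints, to
$\left(\begin{smallmatrix}1&s\\0&1\end{smallmatrix}\right)\left(\begin{smallmatrix}1&0\\s&1\end{smallmatrix}\right)$,
because both paths consist of positive definite symmetric matrices. So the monodromy, relative to the boundary, is the product of a right and a left Dehn twist about two curves that cross once. This is the classical open book of the figure-eight knot in $S^3$ \cite[Chapter 5]{BZ}.

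By a theorem of Hilden, Lozano, and Montesinos \cite{HLM}, every closed connected orientable three-manifold $Y$ is a finite cover of $S^3$ branched over that knot. Let $E\subseteq Y$ be the preimage of $E_0$. Near a point over the knot with branching order $n\ge1$, the angle $\theta$ lifts to $\bbR/n\bbZ$. There we use the coordinates $\alpha$ and $w':=\sqrt{nI/\pi}\,e^{2\pi i\theta/n}$. Different lifts change $w'$ by a root of unity, so these charts extend the smooth structure of $E$ to $Y$. In them the volume is Lebesgue measure and $\dot w'=(\lambda\cos2\alpha+2\pi i/n)w'$. The claim follows because the smooth structure of a three-manifold is unique up to diffeomorphism.
\end{proof}

\subsection{A solid cylinder}

Let $D\subseteq\bbC$ be the closed disc of area one, with points written as $\sqrt{J/\pi}\,e^{2\pi i\theta}$ for $J\in[0,1]$. Fix a smooth odd function $\zeta$ on $[-1,1]$ with
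\[
\zeta(x)=x\ \text{ on }[0,\tfrac13],\qquad\zeta\ge\tfrac13\ \text{ on }[\tfrac13,\tfrac23],\qquad\zeta(x)=1-x\ \text{ on }[\tfrac23,1].
\]
Let $a:=\int_{1/4}^{3/4}\zeta^{-1}$. Fix a smooth $\Omega$ with $\Omega=3$ on $[0,\frac14]$, $\Omega=0$ on $[\frac34,1]$, and $\int_{1/4}^{3/4}\Omega\,\zeta^{-1}=\frac a2$. On $D\times[-1,1]$ consider the smooth field
\begin{equation}\label{3.2}
X:=6\lambda\big[\zeta'(x)\,\zeta(J)\partial_J-\zeta'(J)\,\zeta(x)\partial_x\big]+\Omega(J)\partial_\theta.
\end{equation}
It preserves $dJ\,d\theta\,dx$ and describes two vortex rings, one above the other. We will cut out a ball containing both vortex cores, and replace it by the complement of a neighborhood of an equilibrium in $Y_0$.

\begin{lemma}\label{L.3.2}
The cylinder $D\times[-1,1]$ completes $E_0$. This can be done so that near its boundary the field is $X$ and the volume is a constant multiple of $dJ\,d\theta\,dx$.
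\end{lemma}

\begin{proof}
{\bf A block in the cylinder.} The function $h:=\zeta(J)\zeta(x)$ is conserved by $X$. Let $h_0:=\frac1{100}$ and
\[
N_1:=\{|h|\le h_0\}\setminus\{J<\tfrac14,\ |x|<\tfrac14\}.
\]
Orbits enter $N_1$ through the annulus $\{J=\frac14,\ |x|\le4h_0\}$ and leave it through the two discs $\{|x|=\frac14,\ J\le4h_0\}$. An orbit with $h>0$ travels out along $x=0$, up along $J=1$, in along $x=1$, and down along $J=0$. The case $h<0$ is symmetric.

On each of these four stretches, one of $J,x$ crosses $[\frac14,\frac34]$ while $\zeta'=\pm1$ at the other. So each takes time $\frac a{6\lambda}$, and the four increments of $\theta$ are $\frac1{6\lambda}$ times $\frac a2,0,\frac a2,3a$. Between the stretches the orbit crosses three corner squares of side $\frac14$, where the flow is linear. It spends time $\frac1{6\lambda}\log\frac1{16|h|}$ in each, with $\dot\theta$ equal to $0,0,3$, respectively. The total time and the total increment of $\theta$ are therefore both equal to
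\begin{equation}\label{3.3}
T(h):=\frac1{6\lambda}\Big(4a+3\log\frac1{16|h|}\Big)=\frac1{2\lambda}\log\frac{R^2}{|h|},\qquad R:=\tfrac14e^{2a/3}.
\end{equation}
Orbits entering with $h=0$ never leave, and we set $T(0):=\infty$.

{\bf A block in $Y_0$.} Near the equilibrium $(w,\alpha)=(0,\frac\pi2)$, let
\[
J:=K v_2^2/2=KI\sin^2\alpha,\qquad x:=Kv_1/v_2=K\cot\alpha,
\]
with a large constant $K$. Then $(\sqrt{J/\pi}\,e^{2\pi i\theta},x)$ is a smooth chart of $Y_0$ whose range includes $\{J\le2R,\ |x|\le2R\}$. In it the volume is a constant multiple of $dJ\,d\theta\,dx$, and
\[
\dot J=-2\lambda J,\qquad\dot x=2\lambda x,\qquad\dot\theta=1.
\]
Here let $h:=Jx$ and $N_0:=\{J\le R,\ |x|\le R,\ |h|\le h_0\}$. Orbits enter $N_0$ through an annulus in $\{J=R\}$ and leave it through two discs in $\{|x|=R\}$. The transit time and the increment of $\theta$ are again given by \eqref{3.3}.

{\bf Exchanging the blocks.} In either block, label a point by $(h,\theta,t)$ if it is reached at time $t\le T(h)$ from the point $(h,\theta)$ of the entrance annulus. Matching labels defines a diffeomorphism
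\[
\Xi:N_0\cap\{J>0\}\to N_1\cap\{0<J<1,\ |x|<1\}
\]
which conjugates the two fields. Both volumes are constant multiples of $dh\,d\theta\,dt$, so $\Xi$ preserves volume once we rescale the volume of the cylinder. The same definition works for $|h|$ slightly above $h_0$ and $t$ slightly outside $[0,T(h)]$. Because the transit data agree, near the exit discs we have
\[
\Xi(J,\theta,x)=\Big(\frac{Jx}{x'},\ \theta+\frac1\lambda\log\frac{|x|}R,\ x'\Big),\qquad x':=\frac{R^3}{4x^3}.
\]
This multiplies $\sqrt{J/\pi}\,e^{2\pi i\theta}$ by a smooth nonzero function of $x$, so it extends smoothly across $J=0$.

Thus $\Xi$ identifies a neighborhood of the sphere $\partial N_0$ with a neighborhood of the sphere that separates $N_1$ from its complement in the cylinder. Use it to glue $N_1$ to $Y_0\setminus N_0$. The result carries a smooth volume and a smooth no-flow field. It completes $E_0$, through the map that is the identity outside $N_0$ and $\Xi$ inside $N_0$.

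It remains to identify this manifold. Round the edges of the two spheres within their neighborhoods. By Alexander's theorem and Lemma \ref{L.3.1}, the piece removed from the interior of the cylinder and the piece of $Y_0$ put in its place are both smooth balls. Every diffeomorphism of $S^2$ extends over the ball \cite{S}. So the new manifold is diffeomorphic to $D\times[-1,1]$ by a map that is the identity near the boundary.
\end{proof}

\subsection{Products of manifolds}

Near the boundary of the cylinder, the field \eqref{3.2} is built from the contractions $(1-J)\partial_J$ and $(\pm1-x)\partial_x$. The next lemma shows that such a contraction can be made to fill any manifold.

\begin{lemma}\label{L.3.3}
Let $\cD$ be a compact manifold with nonempty smooth boundary, equipped with a volume and a smooth vector field $Z$. Assume that on a collar $\partial\cD\times\{0\le r<r_0\}$, the volume is the product of $dr$ and a volume on $\partial\cD$, and $Z=-r\partial_r$. Let $M$ be a compact connected manifold of the same dimension, in whose interior $\cD$ embeds. Then there is a diffeomorphism $\iota$ from the interior of $\cD$ onto an open full-measure subset of the interior of $M$, under which the volume extends to a volume on $M$ and $Z$ extends to a smooth no-flow field on $M$.
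\end{lemma}

\begin{proof}
Regard $\cD$ as a subset of $M$, fix $r_1\in(0,r_0)$, and let $\cD_1:=\cD\setminus\{r<r_1\}$. Each component $U$ of $M\setminus\cD_1$ contains at least one component of $\{r<r_1\}$. Let $v_U>0$ be the volume of $U\cap\cD$, measured in $\cD$. Choose a volume on $M$ that agrees with that of $\cD$ near $\cD_1$ and gives each $U$ mass $v_U$.

Let $Z_1$ be a smooth field that equals $Z$ near $\cD_1$ and is supported in the interior of $\cD$. Its flux into $U$ across $\{r=r_1\}$ is $v_U$, and its divergence is $-1$ near that hypersurface. So on $U$ the function $-1-\dv Z_1$ has compact support and integral zero. By Lemma \ref{L.4.1}, it is the divergence of a no-flow field with compact support in $U$. Adding these fields to $Z_1$, we get a smooth no-flow field $Z'$ with $Z'=Z$ near $\cD_1$ and
\[
\dv Z'=-1\qquad\text{on }M\setminus\cD_1.
\]

Let $\iota$ be the identity on $\cD_1$. For $q\in\partial\cD$ and $t\ge0$, let $\iota(q,r_1e^{-t})$ be the image of $(q,r_1)$ under the time-$t$ map of $Z'$. Then $\iota$ is the identity near $\cD_1$, and it is a local diffeomorphism that takes $Z$ to $Z'$. It is injective because $Z'$ points out of $\cD_1$, so that no orbit crosses $\partial\cD_1$ twice. It preserves volume because $Z$ and $Z'$ both have divergence $-1$ outside $\cD_1$. Finally, $M$ and $\cD$ have the same total volume, so the image of $\iota$ has full measure.
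\end{proof}

\begin{lemma}\label{L.3.4}
If $M=M_1\times M_2$ is as in Theorem \ref{T.2}(i) and $m=\dim M-3$, then $M$ completes $E_0\times\bbT^m$.
\end{lemma}

\begin{proof}
Let $m_1:=\dim M_1-2$ and $m_2:=\dim M_2-1$. The torus $\bbT^j$ embeds in $\bbR^{j+1}$ with trivial normal bundle. So $D\times\bbT^{m_1}$ and $[-1,1]\times\bbT^{m_2}$ embed in coordinate balls of $M_1$ and $M_2$. Apply Lemma \ref{L.3.3} to the first with $r=1-J$ and $Z=\zeta(J)\partial_J$, and to the second with $r=1-|x|$ and $Z=\zeta(x)\partial_x$. Call the resulting maps $\iota_1$ and $\iota_2$.

The fields $\zeta(J)\partial_J$ and $\zeta(x)\partial_x$ then extend to smooth no-flow fields on $M_1$ and $M_2$. The functions $\zeta'(J)$ and $\zeta'(x)$ equal $-1$ outside compact subsets of the interiors, and $\Omega(J)\partial_\theta$ vanishes outside such a set. So these extend smoothly too. Hence under $\iota_1\times\iota_2$, the field \eqref{3.2} extends to a smooth no-flow field on $M$, and $dJ\,d\theta\,dx\,dy$ extends to a volume.

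Now take the completion from Lemma \ref{L.3.2} and multiply it by $\bbT^m$. Its field and (up to a constant factor) its volume differ from those above only on a compact subset of the interior. So they extend to $M$ as well.
\end{proof}

\subsection{Two dimensions}

Here we use the pillowcase $S:=\bbT^2/\{p\sim-p\}$. It is a sphere with four cone points $c_1,\dots,c_4$, the images of the points $p=-p$. The matrix
\[
A^3=\begin{pmatrix}13&8\\8&5\end{pmatrix}=A_1^2,\qquad\text{where }A_1:=\begin{pmatrix}3&2\\2&1\end{pmatrix},
\]
acts on $S$. It fixes the cone points and the regular point $c_0:=\pm(\frac14,0)$. Around each $c_i$ we use polar eigencoordinates $(I,\alpha)$ as before, with $\alpha$ taken modulo $\pi$ at the cone points. In them $A^3$ is the time-three map of \eqref{3.1}, which has stream function $\lambda I\sin2\alpha$.

\begin{lemma}\label{L.3.5}
On both the square and the torus there is a divergence-free field, satisfying the boundary conditions and having the regularity in Theorem \ref{T.1}(ii), whose flow maps $\varphi^t$ satisfy \eqref{1.3}.
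\end{lemma}

\begin{proof}
We first turn $S$ into $\overline{Q_2}$. At each cone point that is not removed below, we declare $\sqrt I\,e^{2i\alpha}$ to be a smooth coordinate. This chart preserves area. In it the stream function is positively homogeneous of degree two and smooth off the origin.

{\bf The square.} Replace $c_0$ by the boundary circle $\{I=0\}$. This gives a closed disc, and \eqref{3.1} is smooth up to its boundary and tangent to it. There are four boundary equilibria. Near each, the coordinates $(J,x)=(v_2^2/2,\,v_1/v_2)$ or $(v_1^2/2,\,v_2/v_1)$ preserve area and make the stream function $2\lambda Jx$. Identify the half-plane $\{J\ge0\}$ with a quadrant by the area-preserving map $re^{i\vartheta}\mapsto\sqrt2\,re^{i\vartheta/2}$, and declare this to be a smooth chart. The stream function becomes a multiple of $r^2\sin4\vartheta$ in the polar coordinates of the quadrant, so it is again homogeneous of degree two. We now have a disc with four corners, which is diffeomorphic to $[0,1]^2$.

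{\bf The torus.} Replace $c_1$ and $c_2$ by circles $\{I=0\}$. Glue these together, using the coordinates $(I,\alpha)$ on the side of $c_1$ and $(-I,-\alpha)$ on the side of $c_2$. This change of signs preserves both $dI\wedge d\alpha$ and \eqref{3.1}. So we obtain a torus, on which $A^3$ acts smoothly except at $c_3$ and $c_4$.

This action is trivial on first homology. Indeed, $A_1$ fixes all cone points and is diagonal in the eigencoordinates, so it respects the gluing. It reverses orientation and preserves the glued circle, which is nonseparating. Its action on homology therefore has determinant $-1$ and an eigenvalue $\pm1$. So the eigenvalues are $1$ and $-1$, and the square of this action is the identity.

{\bf The velocity field.} In both cases, Moser's theorem identifies our surface and its normalized area with $\overline{Q_2}$ and Lebesgue measure. Let $T$ be the map induced by $A^3$. Let $H$ equal $3\lambda I\sin2\alpha$ near the remaining cone points and near the boundary (if any), cut off smoothly in $I$. Let $v$ be the field with stream function $H$, signed as in \eqref{3.1}. Up to smooth changes of coordinates, $v$ is homogeneous of degree one near the cone points and corners, and it is smooth elsewhere. Hence it is Lipschitz. Its dyadic piece at distance about $2^{-j}$ from a singular point has $W^{s,p}$ norm $O(2^{-j(1+2/p-s)})$, so $v\in W^{s,p}$ for $s<1+\frac2p$.

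Let $\Theta$ be the time-one map of $v$. It agrees with $T$ near the singular points and the boundary. So $T\circ\Theta^{-1}$ is a smooth area-preserving diffeomorphism. On the square it has compact support, and is therefore smoothly isotopic to the identity through compactly supported maps \cite{S}. On the torus it acts trivially on homology, and is therefore also smoothly isotopic to the identity \cite[Chapters 1 and 2]{FM}. Moser's argument with a parameter makes these isotopies area preserving. Thus $T\circ\Theta^{-1}$ is the time-one map of a smooth time-dependent divergence-free field $v'$, which vanishes near the boundary. Let $u$ run through $v$ and then $v'$ in each unit time interval, with time reparametrized so that $u$ vanishes near the switching times. Then $u$ has the required regularity and $\varphi^1=T$.

{\bf Mixing.} The natural map $\Pi:\bbT^2\to Q_2$ is defined and smooth off a finite set $P$. It preserves Lebesgue measure and satisfies $\Pi\circ A^3=T\circ\Pi$ and $|D\Pi|\le C\operatorname{dist}(\cdot,P)^{-1}$. Let $f$ have Lipschitz norm one. Cutting $f\circ\Pi$ off within distance $\eps$ of $P$ changes it by $O(\eps^2)$ in $L^1$ and leaves a function with Lipschitz norm $O(\eps^{-1})$. Correlations of Lipschitz functions under the cat map decay exponentially. Choosing $\eps$ as at the end of Lemma \ref{L.2.6}, we get \eqref{1.3} at integer times, with Lipschitz norms. It extends to all times because $\varphi^{n+t}=\varphi^t\circ T^n$ and the maps $\varphi^t$, $t\in[0,1]$, are uniformly Lipschitz.
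\end{proof}

\subsection{Proofs of Theorems \ref{T.1} and \ref{T.2}}

Theorem \ref{T.2} follows from Lemma \ref{L.2.6}, together with Lemma \ref{L.3.4} for (i) and Lemma \ref{L.3.1} for (ii).

For Theorem \ref{T.1} with $d\ge3$, apply Theorem \ref{T.2}(i) to $[0,1]^{d-1}\times[0,1]$ or $\bbT^{d-1}\times\bbT$. For $d=2$, apply Lemma \ref{L.3.5}. In each case we have a field of the stated regularity that satisfies \eqref{1.3}, and $\int\rho(\cdot,t)\,g=\int\rho_0\,(g\circ\varphi^t)$.

It suffices to prove \eqref{1.2} for $\sigma<\frac12$. Let $P_N$ project onto the Fourier modes (cosine modes on the cube) of frequency at most $N$. It preserves means, and
\[
\|f-P_Nf\|_{L^2}\le CN^{-\sigma}\|f\|_{H^\sigma},\qquad\|P_Nf\|_{C^\ell}\le CN^{\ell+d}\|f\|_{L^2}.
\]
So the left side of \eqref{1.2} is at most $C(N^{-\sigma}+N^{2\ell+2d}e^{-\gamma t})\|\rho_0\|_{H^\sigma}\|g\|_{H^\sigma}$. Taking $N=e^{\delta t}$ with a small $\delta>0$ proves \eqref{1.2}.

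By duality, \eqref{1.2} gives exponential decay of $\|\rho(\cdot,t)\|_{\dot H^{-1/2}}$. Indicators of balls are uniformly bounded in $H^\sigma$ for $\sigma<\frac12$, so averages of $\rho(\cdot,t)$ over balls of radius $\eps$ are at most $C\eps^{-d}e^{-\gamma_\sigma t}\|\rho_0\|_{H^\sigma}$. Hence the geometric mixing scale is $O(e^{-\gamma_\sigma t/d})$ for every $\kappa$.

If $\rho_0$ is merely bounded, then \eqref{1.2} and density show that $\rho(\cdot,t)\to0$ weakly in $L^2$. This convergence is uniform on precompact sets of test functions, such as the unit ball of $H^{1/2}$ and the indicators of balls of a fixed radius. So both mixing scales tend to zero, and the proof is complete. \qed

\section{Appendix: The Divergence Equation}

We include the following standard fact because we need it in the presence of corners.

\begin{lemma}\label{L.4.1}
Let $U$ be a connected manifold with corners and a volume, and let $g\in C_c^\infty(U)$ have integral zero (its support may meet $\partial U$). Then $g=\dv Y$ for a smooth compactly supported no-flow field $Y$.
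\end{lemma}

\begin{proof}
Split $g$ by a partition of unity, and use bump functions to pass the integrals of the pieces along chains of overlapping charts. This writes $g$ as a finite sum of functions of integral zero, each compactly supported in a chart $[0,1)^j\times(0,1)^{n-j}$. In such a chart we absorb the density into $g$ and $Y$, so that the volume is Lebesgue measure.

Take $b\in C_c^\infty((0,1))$ with $\int b=1$. Let $g_0:=g$ and $g_i:=b(x_i)\int_0^1g_{i-1}\,dx_i$ for $1\le i\le n$, so that $g_n=0$. Let $Y_i$ be the integral of $g_{i-1}-g_i$ in the $i$-th variable from $0$ to $x_i$. Then $Y_i$ has compact support in the chart and vanishes on $\{x_i=0\}$, and $\sum_i\partial_iY_i=g$.
\end{proof}

\end{document}
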